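\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Eigenvalues of Brownian Motion on $\GL(n,\C)$]{Eigenvalues of Brownian Motion on $\GL(n,\C)$:\\ Exact Joint Density and Local Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

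\begin{abstract}
The exact theory of products of random matrices rests on bi-unitary invariance, which rules out factors close to the identity. Long products of such factors converge to Brownian motion on $\GL(n,\C)$. We compute the joint density of its eigenvalues for every dimension, every time and every unitary initial condition. The logarithms of the eigenvalues form a Coulomb gas whose weight is Gaussian in the radial direction, and whose angular weight is a Gaussian deconvolution of the heat kernel of the unitary group. Although this gas has a many-body weight, we are able to determine its local statistics as $n\to\infty$. They are those of the Ginibre ensemble at every bulk point and at every edge point off the unit circle. The results cover the two-parameter family of Brownian motions, including the degenerate one with Hermitian increments.
\end{abstract}

\maketitle

\section{Introduction}

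Products of independent complex random matrices are well understood when the factors are bi-unitarily invariant. Kieburg and K\"osters \cite{KKa,KK} showed that the spherical transform governs both the singular values and the eigenvalues of such products. For their polynomial ensembles of derivative type, a class closed under multiplication, the eigenvalues have the joint density
\begin{equation}\label{eq:KK}
C\prod_{j<l}|z_l-z_j|^2\prod_{j=1}^n \mathsf w(|z_j|^2)
\end{equation}
with a weight function $\mathsf w$. Formulas of this kind are the starting point for the local statistics of products of Ginibre and truncated unitary matrices \cite{AB,LW}.

A natural next step, taken up in \cite[Section 4]{KK}, is to let the number of factors vary continuously. However, a bi-unitarily invariant factor is never close to the identity, since it contains a Haar unitary matrix. The products which describe an evolution in continuous time have instead the form
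\begin{equation}\label{eq:product}
U_0\,\big(1+\sqrt{t/M}\,Z_1\big)\cdots\big(1+\sqrt{t/M}\,Z_M\big),
\end{equation}
with independent Ginibre matrices $Z_j$ whose entries have variance $1/n$. As $M\to\infty$, they converge in distribution to \emph{Brownian motion on $\GL(n,\C)$} at time $t$, started at $U_0$. The increments are invariant only under unitary conjugation. The spherical transform no longer sees the eigenvalues, and the spectrum is not rotationally symmetric.

The eigenvalues of this process have been studied since the work of Biane \cite{Bi1,Bi2}, who introduced its free limit. The limiting domain was found in the physics literature \cite{GJJN,LNW}, and convergence in $*$-distribution was proved by Kemp \cite{Kemp}. The Brown measure of the limit was computed by Driver, Hall and Kemp \cite{DHK}, with extensions by Ho and Zhong \cite{HZ} and by Hall and Ho \cite{HH1}. Convergence of the empirical eigenvalue distribution, conjectured by Biane, was established only recently by Brailovskaya, Cook, Kemp and Parraud \cite{BCKP}. All these results concern the global scale. Local universality is known for matrices with independent entries \cite{CES,MO}, but to our knowledge neither the joint density nor any local eigenvalue statistic has been obtained for the limit of \eqref{eq:product}.

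We settle both questions for an arbitrary unitary matrix $U_0$. Write the eigenvalues as $z_j=e^{iw_j}$ with $w_j=\theta_j+i\eta_j$. Our first result, Theorem~\ref{thm:density}, states that their joint density is proportional to
\begin{equation}\label{eq:intro}
\prod_{j<l}\Big|\sin\frac{w_l-w_j}{2}\Big|^2\;\prod_{j=1}^n e^{-n\eta_j^2/t}\;\;G(\theta_1,\dots,\theta_n),
\end{equation}
where $G$ is explicit and depends only on the angles. Our main result, Theorem~\ref{thm:univ}, states that on the scale $n^{-1/2}$ all correlation functions converge to those of the Ginibre ensemble, in the bulk and at the edge. It holds at a prescribed point of the spectrum, for all times, and with no assumption on the sequence of initial matrices. The global law follows from it without any estimate on smallest singular values.

Concerning the method, we derive \eqref{eq:intro} by comparing the Schur decomposition with the Iwasawa decomposition, as is done in the bi-unitarily invariant case in \cite[Section 5]{KK}. The difference is that the unitary part of the Iwasawa decomposition is no longer Haar distributed, and we compute its law. On the level of polynomial moments, \eqref{eq:intro} reflects Hall's Segal--Bargmann transform \cite{Hall} and the second moment identity of \cite{HH2}. These moments grow like log-normal ones, so they do not by themselves identify a law. Orbital integrals of heat kernels have also been computed in a geometric setting by Bismut \cite{Bis}.

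The function $G$ arises from a backward heat flow, and we never estimate it. Instead, we convolve the correlation functions with a Gaussian. This turns them into averages of ratios of characteristic polynomials of a Brownian motion on the \emph{unitary} group. Such averages are determinants, as for all polynomial ensembles \cite{BOS,ASW}, and we analyse them with the contours familiar from the deformed GUE \cite{Joh,Shch}. The convolution is then removed using only the positivity of $G$. The Ginibre kernel emerges as a Gaussian transform of the sine kernel, as it does in the regime of weak non-Hermiticity \cite{FKS}.

Section~\ref{sec:prel} fixes the notation and describes the limiting domain. Section~\ref{sec:main} contains the main results and the proof of the density formula. Ratios of characteristic polynomials are studied in Section~\ref{sec:ratios}, and universality is proved in Section~\ref{sec:proof}. Section~\ref{sec:concl} lists some questions that remain open.

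\section{Preliminaries}\label{sec:prel}

We write $\T=\R/2\pi\Z$ and regard functions and measures on $\T^n$ as periodic ones on $\R^n$. For vectors $w$ of any length and for $\sigma>0$, put
\[
S(t)=2\sin\frac t2,\qquad \Delta(w)=\prod_{j<l}S(w_l-w_j),\qquad N_\sigma(t)=\frac{e^{-t^2/2\sigma}}{\sqrt{2\pi\sigma}} .
\]
For a vector $x$, $N_\sigma(x)$ means $\prod_jN_\sigma(x_j)$. Let $\rho_l=l-(n+1)/2$. For $w\in\C^n$, the function $\Delta(w)$ is a constant multiple of $\det[e^{i\rho_lw_j}]$.

\subsection{The Brownian Motions}
Let $H_t,H_t'$ be independent Hermitian Brownian motions with $\E\,(H_t)_{jk}(H_t)_{lm}=\delta_{jm}\delta_{kl}\,t/n$. Fix $a\ge0$ and $b>0$, and consider the Stratonovich equation
\begin{equation}\label{eq:SDE}
dB_t=B_t\circ\big(\sqrt b\,dH_t+i\sqrt a\,dH'_t\big),\qquad B_0=U_0\in{\rm U}(n).
\end{equation}
Time can be absorbed into $a$ and $b$, so we study $B=B_1$. The limit of \eqref{eq:product} corresponds to $a=b=t/2$. Throughout,
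\[
s=a+b,\qquad \sigma=b/n,\qquad h=s/n .
\]
The eigenvalues of $U_0$ are denoted by $e^{i\varphi_1},\dots,e^{i\varphi_n}$. Those of $B$, in uniformly random order, are denoted by $e^{iw_1},\dots,e^{iw_n}$, where $w_j=\theta_j+i\eta_j\in\T+i\R$.

\subsection{The Heat Kernel of the Unitary Group}
Let $U$ be the solution of \eqref{eq:SDE} at time $1$ with $(a,b)$ replaced by $(s,0)$. This is a Brownian motion on ${\rm U}(n)$. The irreducible characters $\chi_\lambda$, indexed by integers $\lambda_1\le\dots\le\lambda_n$, satisfy $\E\chi_\lambda(U)=e^{-hc_\lambda/2}\chi_\lambda(U_0)$ with $c_\lambda=|\lambda+\rho|^2-|\rho|^2$. Hence the eigenangles of $U$ have the density $p(\theta)\Delta(\theta)^2$ on $\T^n$, where
\begin{equation}\label{eq:p}
p(\theta)=\frac{1}{(2\pi)^nn!}\sum_\lambda e^{-hc_\lambda/2}\,\overline{\chi_\lambda(\varphi)}\,\chi_\lambda(\theta)
\end{equation}
is smooth. We write $\E_U$ for the expectation with respect to this density. If the $e^{i\varphi_j}$ are distinct and $\xi$ is a standard Gaussian vector, then
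\begin{equation}\label{eq:KM}
\E_U[\psi(\theta)]=e^{h|\rho|^2/2}\;\frac{\E\,(\psi\Delta)(\varphi+\sqrt h\,\xi)}{\Delta(\varphi)}
\end{equation}
for every continuous symmetric function $\psi$ on $\T^n$. Indeed, this holds for characters by Weyl's formula, and their span is dense.

\subsection{The Limiting Domain}\label{sub:domain}
The following objects depend on $n$ through $U_0$. Let $P_0(w)=\prod_lS(w-\varphi_l)$. In the upper half-plane $\C_+$, let $f=\frac1n\log P_0$ (any branch) and
\[
F(w)=w+sf'(w)=w+\frac{s}{2n}\sum_{l=1}^n\cot\frac{w-\varphi_l}{2}.
\]
With $I(w)=\frac1n\sum_l|S(w-\varphi_l)|^{-2}$, we have
\[
\im F(\alpha+i\beta)=\beta-s\,I(\alpha+i\beta)\sinh\beta
=\beta\Big(1-\frac sn\sum_{l=1}^n\sum_{r\in\Z}\frac1{(\alpha-\varphi_l+2\pi r)^2+\beta^2}\Big).
\]
The last bracket increases with $\beta$. Thus $\Omega=\{w\in\C_+:\im F(w)>0\}$ is the region above a graph, and $\im F<0$ below this graph. We use the following result of Biane \cite{Bi2} and, for general $U_0$, Zhong \cite{Zh}, written in logarithmic coordinates: \emph{$F$ maps $\Omega$ conformally onto $\C_+$ and extends to a homeomorphism of the closures.} Let $\omega$ be the inverse map.

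On $\overline\Omega$ we have $sI(w)\le\beta/\sinh\beta\le1$, where $\beta=\im w$. Since $|\frac12\cot\frac t2|\le\frac12+|S(t)|^{-1}$ and $|f''|\le I$, it follows that
\begin{equation}\label{eq:bounds}
|S(w-\varphi_l)|^2\ge\frac sn,\qquad |f'(w)|\le\frac12+\frac1{\sqrt s},\qquad |F'(w)-1|\le\frac{\beta}{\sinh\beta}
\end{equation}
for $w\in\overline\Omega$. In particular, $\omega(y)-y$ is bounded uniformly in $n$, and $\re\omega'\ge\frac12$ in $\C_+$. Set
\[
\Phi_y(w)=f(w)+\frac{(w-y)^2}{2s},\qquad g_+(y)=\Phi_y(\omega(y)),\qquad g_-(y)=\overline{g_+(\bar y)} .
\]
Then $\Phi_y'(w)=(F(w)-y)/s$ and $g_+'(y)=(y-\omega(y))/s$. For real $y$, define
\begin{equation}\label{eq:VmT}
V=\re g_+,\qquad m=\frac{\im\omega}{s},\qquad T(y)=y-2bV'(y)=\frac{(a-b)y+2b\re\omega(y)}{s}.
\end{equation}
The function $T$ is non-decreasing, and $T(y)-y$ is bounded. The function $m/\pi$ is a probability density on $\T$, because $\omega(y)-y$ is periodic, bounded and tends to $is/2$ at $i\infty$.

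We will work near points $y_*\in\R$ with
\begin{equation}\label{eq:regular}
m(y_*)\ge c_0
\end{equation}
for a fixed $c_0>0$. Positive constants $c,C$ may depend on $a,b,c_0$, on the order of the correlation function and on compact sets under consideration, but not on $n$, $U_0$ or $y_*$. By \eqref{eq:bounds} and \eqref{eq:regular}, $|F'(\omega(y_*))-1|\le1-c$. Hence $\omega$ and $g_\pm$ extend holomorphically, with bounded derivatives, to a disc of radius $c$ about $y_*$. On this disc $\re\omega'\ge\frac12+c$, and so $c\le T'\le C$ on its real diameter, even if $a=0$.

The limiting domain and the limiting measure on it are
\begin{equation}\label{eq:mu}
\Sigma=\{T(y)+i\eta:\ y\in\R,\ |\eta|<2b\,m(y)\},\qquad \mu(d\theta\,d\eta)=\frac{d\theta\,d\eta}{4\pi b\,T'(y)},
\end{equation}
where $\theta=T(y)$. The mass of $\mu$ on the cylinder $\T+i\R$ is $\int_\T m/\pi=1$. In the variable $z=e^{iw}$, this is the Brown measure found in \cite{DHK,HZ,HH1}, but we will not use this fact.

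\section{Main Results}\label{sec:main}

We begin with the result at finite $n$.

\begin{theorem}[Joint Density of the Eigenvalues]\label{thm:density}
There is a unique finite positive measure $G$ on $\T^n$ with $G*N_\sigma=p$, and the law of $(w_1,\dots,w_n)$ is
\begin{equation}\label{eq:density}
e^{-2\sigma|\rho|^2}\,|\Delta(w)|^2\,N_\sigma(\eta)\,d\eta\;G(d\theta).
\end{equation}
If $a>0$, then $G$ has the smooth density
\begin{equation}\label{eq:G}
G(\theta)=\frac{1}{(2\pi)^nn!}\sum_\lambda e^{-hc_\lambda/2}\,\overline{\chi_\lambda(\varphi)}\sum_{\nu\in\Z^n}K_{\lambda\nu}\,e^{\sigma|\nu|^2/2+i\nu\cdot\theta},
\end{equation}
where $K_{\lambda\nu}$ is the coefficient of $e^{i\nu\cdot\theta}$ in $\chi_\lambda(\theta)$, i.e.\ a Kostka number.
\end{theorem}

\begin{proof}
Replace $U_0$ by a Haar distributed conjugate. This does not change the law of the eigenvalues, and it makes $B$ conjugation invariant.

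\emph{Step 1: The Iwasawa decomposition.} Write $B_t=R_tQ_t$, with $R_t$ upper triangular with positive diagonal and $Q_t$ unitary. The following computation is classical in the bi-invariant setting, cf.\ \cite{NRW}. With $Y=\sqrt bH+i\sqrt aH'$, we have
\[
R^{-1}\circ dR+(\circ\,dQ)\,Q^{-1}=Q\,(\circ\,dY)\,Q^{-1}.
\]
The It\^o integrals $\tilde H=\int Q\,dH\,Q^{-1}$ and $\tilde H'=\int Q\,dH'\,Q^{-1}$ are again independent Hermitian Brownian motions, independent of $U_0$. Split $\tilde H=\tilde H_-+\tilde H_0+\tilde H_+$ into its strictly lower, diagonal and strictly upper parts. The martingale part of $dQ\,Q^{-1}$ is then
\[
dA=\sqrt b\,(d\tilde H_--d\tilde H_+)+i\sqrt a\,d\tilde H'.
\]
The It\^o correction on the right-hand side equals
\[
\tfrac12\big[dA,\sqrt b\,d\tilde H+i\sqrt a\,d\tilde H'\big]=b\,[d\tilde H_-,d\tilde H_+]=2\sigma\diag(\rho)\,dt .
\]
It is real and diagonal, so it contributes only to $R$. Therefore $dQ=(\circ\,dA)\,Q$ and $\log (R_t)_{jj}=\sqrt b\,(\tilde H_t)_{jj}+2\sigma\rho_jt$. At time $1$, the variables $x_j=\log R_{jj}$ have the joint density $N_\sigma(x-2\sigma\rho)$, and they are independent of $Q=Q_1$.

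The off-diagonal entries of $A_1$ have variance $s/n$, and the diagonal ones have variance $a/n$. Hence, in an irreducible representation $\pi_\lambda$ with diagonal generators $E_{jj}$,
\[
\E\,\pi_\lambda(QU_0^{-1})=\exp\Big(-\frac h2c_\lambda+\frac\sigma2\sum_jd\pi_\lambda(E_{jj})^2\Big).
\]
Let $\xi$ be an independent standard Gaussian vector, viewed as a diagonal matrix. Multiplying $Q$ from the left by $e^{i\sqrt\sigma\xi}$ cancels the second term in the exponent. Thus
\begin{equation}\label{eq:QU}
e^{i\sqrt\sigma\xi}\,Q\ \text{ has the same law as }\ U .
\end{equation}

\emph{Step 2: The Schur decomposition.} Let $W_\varepsilon$ be an independent Brownian motion on ${\rm U}(n)$ at time $\varepsilon$, started at the identity. Its density $q_\varepsilon$ with respect to Haar measure is a continuous class function. Let $X=RQ$ be any conjugation invariant random element of $\GL(n,\C)$, and put $r_j=R_{jj}$. We claim that for every continuous symmetric $\psi$ with compact support in $(\C\setminus\{0\})^n$,
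\begin{multline}\label{eq:Schur}
\E\,\psi(\text{eigenvalues of }XW_\varepsilon)\\
=C_n\,\E\int_{\T^n}\psi(z)\prod_{j<l}|z_l-z_j|^2\prod_jr_j^{2-2j}\;q_\varepsilon(Q^{-1}e^{i\theta})\,d\theta ,
\end{multline}
where $z_j=r_je^{i\theta_j}$ and $C_n$ depends only on $n$.

Suppose first that $X$ has a continuous, compactly supported Lebesgue density. Then so does $XW_\varepsilon$; call it $\mathsf f$. By the Schur decomposition, its eigenvalue density is proportional to $\prod_{j<l}|z_l-z_j|^2\int\mathsf f(\diag z+\mathsf n)\,d\mathsf n$, where $\mathsf n$ runs over the strictly upper triangular matrices. The decomposition into $R$ and $Q$ has the Jacobian $\prod_jr_j^{2j-1}$. (See \cite{For} for both Jacobians.) So the joint density of $(r,QW_\varepsilon)$ at $(r,e^{i\theta})$ is proportional to $\prod_jr_j^{2j-1}\int\mathsf f(\diag z+\mathsf n)\,d\mathsf n$. Comparing the two expressions and using $d^2z_j=r_j\,dr_j\,d\theta_j$ gives \eqref{eq:Schur}. Both sides of \eqref{eq:Schur} are expectations of bounded continuous functions of $X$, so the general case follows by weak approximation.

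\emph{Step 3: Conclusion.} Apply \eqref{eq:Schur} with $X=B$ and $r_j=e^{x_j}=e^{-\eta_j}$. We have
\[
N_\sigma(x-2\sigma\rho)\prod_jr_j^{2-2j}\ \propto\ N_\sigma(\eta)\prod_jr_j^{1-n},\qquad
\prod_{j<l}|z_l-z_j|^2\prod_jr_j^{1-n}=|\Delta(w)|^2 .
\]
By the independence in Step 1, the eigenvalues of $BW_\varepsilon$ thus have a law proportional to $|\Delta(w)|^2N_\sigma(\eta)\,d\eta\,G_\varepsilon(\theta)\,d\theta$, where
\[
G_\varepsilon(\theta)=\frac{\E\,q_\varepsilon(Q^{-1}e^{i\theta})}{(2\pi)^nn!}\ \ge0 .
\]
By \eqref{eq:QU}, $G_\varepsilon*N_\sigma$ is the function \eqref{eq:p} with $s$ replaced by $s+\varepsilon$. So all Fourier coefficients of $G_\varepsilon$ converge as $\varepsilon\to0$. Hence $G_\varepsilon$ converges weakly to a positive measure $G$ with $G*N_\sigma=p$, and this equation determines $G$. This proves \eqref{eq:density} up to a constant.

For a linear combination $\Psi$ of exponentials $e^{i\alpha w}$ with real $\alpha$, we have
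\begin{equation}\label{eq:Bargmann}
\int_\R|\Psi(\theta+i\eta)|^2N_\sigma(\eta)\,d\eta=\int_\R\big|(e^{-\sigma\partial^2}\Psi)(x)\big|^2N_\sigma(x-\theta)\,dx .
\end{equation}
This follows by expanding the squares, since $\frac12(\alpha+\beta)^2=\alpha^2+\beta^2-\frac12(\alpha-\beta)^2$. Moreover,
\begin{equation}\label{eq:eigen}
e^{-\sigma(\partial_1^2+\dots+\partial_n^2)}\Delta=e^{\sigma|\rho|^2}\Delta .
\end{equation}
Thus the mass of \eqref{eq:density} is $\int p\,\Delta^2=1$, which fixes the constant. Finally, \eqref{eq:G} is the Fourier series of $G$. It converges with all derivatives when $\sigma<h$, because $|\nu|^2\le|\lambda|^2\le c_\lambda$ whenever $K_{\lambda\nu}\ne0$.
\end{proof}

In particular, given the arguments of the eigenvalues, their moduli form a Coulomb gas which depends neither on $a$ nor on $U_0$.

We turn to the local statistics. The upper boundary of $\Sigma$ is the curve $y\mapsto T(y)+2ib\,m(y)$. At a point $y_*$ satisfying \eqref{eq:regular}, we put
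\[
\tau=T'(y_*),\qquad \chi=\tau+2ib\,m'(y_*),
\]
so that $i\chi/|\chi|$ is the outer unit normal. The law \eqref{eq:density} and the domain $\Sigma$ are invariant under complex conjugation, so it is enough to consider the upper half of $\Sigma$.

\begin{theorem}[Bulk and Edge Universality]\label{thm:univ}
Fix $a\ge0$, $b>0$ and $c_0>0$. For each $n$, choose any $U_0\in{\rm U}(n)$, any $y_*$ with $m(y_*)\ge c_0$, and any $\eta_*\in[0,2b\,m(y_*)]$. Define the rescaled eigenvalues $\hat z_j$ by
\[
w_j=T(y_*)+i\eta_*+\frac{i\chi}{|\chi|}\sqrt{\frac{4b\tau}{n}}\;\hat z_j,\qquad -\pi<\theta_j-T(y_*)\le\pi .
\]
Then, for every $k$, the $k$-point correlation measure of $\sum_j\delta_{\hat z_j}$ converges vaguely to $\det[K(\hat z_i,\hat z_j)]_{i,j=1}^k\,d^2\hat z_1\cdots d^2\hat z_k$ in the following two cases.
\begin{enumerate}[(a)]
\item \emph{Bulk.} If $\sqrt n\,(2b\,m(y_*)-\eta_*)\to\infty$, the kernel is
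\[
K(z,z')=\frac1\pi\,e^{z\bar z'-|z|^2/2-|z'|^2/2}.
\]
\item \emph{Edge.} If $\eta_*=2b\,m(y_*)$, the kernel is
\[
K(z,z')=\frac1{2\pi}\,e^{z\bar z'-|z|^2/2-|z'|^2/2}\,\erfc\Big(\frac{z+\bar z'}{\sqrt2}\Big).
\]
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{sec:ratios} and~\ref{sec:proof}. Since $w\mapsto e^{iw}$ is conformal, the theorem applies equally to the eigenvalues themselves.

\begin{examples}\
\begin{enumerate}[(a)]
\item If $U_0$ is Haar distributed, then averaging over $U_0$ makes $G$ constant. We recover \eqref{eq:KK} with the log-normal weight of \cite[Examples 3.6(e)]{KK}.
\item If $U_0$ is the identity, then $F(w)=w+\frac s2\cot\frac w2$, and $\Sigma$ and $\mu$ do not depend on $n$. The set $\{m>0\}$ is an arc for $s\le4$ and the whole circle for $s>4$. Theorem~\ref{thm:univ} covers every point of $\overline\Sigma$ when $s>4$, and all but at most two boundary points when $s\le4$.
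\end{enumerate}
\end{examples}

The global law is a consequence of the local one. For $a>0$ it is due to \cite{BCKP}, where more general initial conditions are allowed. The argument below also applies to $a=0$.

\begin{corollary}[Global Law]
For any sequence of unitary initial conditions and any bounded Lipschitz function $\psi$ on $\T+i\R$, the difference $\frac1n\sum_j\psi(w_j)-\int\psi\,d\mu$ tends to zero in $L^1$.
\end{corollary}

\begin{proof}
Let $\Sigma_\delta$ be the part of $\Sigma$ where $m(y)\ge\delta$ and $|\eta|\le2b\,m(y)-\delta$. Then $\mu(\Sigma_\delta)\ge1-(2+1/b)\delta$. Tile the cylinder by squares of side asymptotic to $L/\sqrt n$, and consider the $O(n/L^2)$ squares $\square$ which meet $\Sigma_\delta$. Since Theorem~\ref{thm:univ} allows arbitrary sequences of base points, it holds uniformly for these squares. By the cases $k=1,2$, the number $\mathcal N(\square)$ of points in $\square$ has mean $n\mu(\square)+o(1)$ and variance at most $n\mu(\square)+o(1)=O(L^2)$. Therefore
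\[
\sum_\square\E\big|\tfrac1n\mathcal N(\square)-\mu(\square)\big|\le C_\delta/L+o(1).
\]
Both measures have total mass one. Now let $n\to\infty$, then $L\to\infty$, and finally $\delta\to0$.
\end{proof}

\section{Ratios of Characteristic Polynomials}\label{sec:ratios}

This section concerns only the unitary matrix $U$. With $\theta$ denoting its eigenangles, let
\[
P(y)=\prod_{j=1}^nS(y-\theta_j),\qquad A(y,\zeta)=\E_U\frac{P(y)}{P(\zeta)}\qquad(\im\zeta\ne0).
\]
The first formula below is an instance of the Giambelli property \cite{BOS,ASW}. The point of the second one is that its integrand has no singularity on the diagonal.

\begin{lemma}[Exact Formulas]\label{lem:ratio}
For $y_1,\dots,y_d\in\C$ and $\zeta_1,\dots,\zeta_d\in\C\setminus\R$ in general position,
\begin{equation}\label{eq:Giambelli}
\E_U\Big[\prod_{i=1}^d\frac{P(y_i)}{P(\zeta_i)}\Big]\det\Big[\frac1{S(y_i-\zeta_l)}\Big]=\det\Big[\frac{A(y_i,\zeta_l)}{S(y_i-\zeta_l)}\Big].
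\end{equation}
Moreover, for $\im\zeta>0$, $\alpha\in\R$ and $\beta>h/2$,
\begin{equation}\label{eq:double}
A(y,\zeta)=\frac1{2\pi ih}\int_{\alpha+i\R}dy'\int_{\R+i\beta}d\zeta'\;e^{[(y'-y)^2-(\zeta'-\zeta)^2]/2h}\,\Xi(y',\zeta'),
\end{equation}
where
\begin{equation}\label{eq:Xi}
\Xi(y,\zeta)=\frac1{iS(y-\zeta)}\sum_\pm\pm\, e^{\pm i(y-\zeta)/2}\,\frac{P_0(y\pm ih/2)}{P_0(\zeta\pm ih/2)} .
\end{equation}
The singularities of $\Xi$ at $y-\zeta\in2\pi\Z$ are removable.
\end{lemma}

\begin{proof}
By continuity we may assume that the $e^{i\varphi_j}$ are distinct. Let $\mathcal T$ be the span of the functions $e_l(y)=e^{i\rho_ly}$, and put
\[
\mathsf c(t)=\frac{e^{int/2}}{S(t)},\qquad D_\theta(y,\zeta)=\frac{P(y)}{P(\zeta)S(y-\zeta)} .
\]
The function $y\mapsto\mathsf c(y-\zeta)-D_\theta(y,\zeta)$ belongs to $\mathcal T$ and agrees with $\mathsf c(y-\zeta)$ at $\theta_1,\dots,\theta_n$. Taking a Schur complement therefore gives
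\[
\det\begin{pmatrix}e_l(\theta_j)&\mathsf c(\theta_j-\zeta_{l'})\\ e_l(y_i)&\mathsf c(y_i-\zeta_{l'})\end{pmatrix}=\det[e_l(\theta_j)]\;\det[D_\theta(y_i,\zeta_{l'})].
\]
Now apply \eqref{eq:KM} to $\psi=\det[D_\theta(y_i,\zeta_{l'})]$. The Gaussian average acts separately on each of the first $n$ rows. It multiplies $e_l(\varphi_j)$ by $e^{-h\rho_l^2/2}$, and it replaces $\mathsf c(\varphi_j-\zeta)$ by $\E\,\mathsf c(\varphi_j-\zeta-\sqrt h\xi)$. Define
\[
\mathcal GX(y,\zeta)=\E\,X\big(y+i\sqrt h\,\xi_1,\ \zeta+\sqrt h\,\xi_2\big),
\]
and note that the average over $\xi_1$ multiplies $e_l(y)$ by $e^{h\rho_l^2/2}$. Taking the Schur complement once more, we obtain
\[
\E_U\det[D_\theta(y_i,\zeta_l)]=\det\big[\mathsf c(y_i-\zeta_l)-\mathcal GX(y_i,\zeta_l)\big],
\]
where $X(y,\zeta)=\mathsf c(y-\zeta)-D_\varphi(y,\zeta)$. The case $d=1$ identifies the entries on the right with $A(y_i,\zeta_l)/S(y_i-\zeta_l)$. This proves \eqref{eq:Giambelli}.

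For $\im\zeta>h/2$ we have
\[
e^{\pm i(y-\zeta)/2}\,\mathcal GX=\mathcal G\big[e^{\pm i(y-\zeta)/2}X(y\pm ih/2,\zeta\pm ih/2)\big],
\]
as one checks on the terms of the Fourier series of $X$. Hence
\[
S(y-\zeta)\,\mathcal GX=\mathcal G\big[e^{in(y-\zeta)/2}-\Xi\big].
\]
Since $\mathcal G$ fixes $e^{in(y-\zeta)/2}$, we conclude that $A=\mathcal G\Xi$. The sum in \eqref{eq:Xi} vanishes when $y-\zeta\in2\pi\Z$, so the contours may be shifted, and \eqref{eq:double} follows. Its right-hand side is entire in $\zeta$, so it remains valid for all $\zeta\in\C_+$.
\end{proof}

For real $\vartheta$, we write $A^\pm(y,\vartheta)=A(y,\vartheta\pm i0)$. Then $A^+$ is given by \eqref{eq:double}, and $A^-(y,\vartheta)=\overline{A^+(\bar y,\vartheta)}$. The quantity that will control the eigenvalues of $B$ is
\begin{equation}\label{eq:R}
\mathcal R(u,v;\vartheta)=\frac{n!}{(n-k)!}\int_{\T^{n-k}}p(\vartheta,x)\,\Delta(u,x)\,\Delta(v,x)\,dx,
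\end{equation}
where $u,v\in\C^k$ and $\vartheta\in\R^k$. For $u=v=\vartheta$, it is the $k$-point correlation function of $U$.

\begin{lemma}[Determinantal Form of $\mathcal R$]\label{lem:R}
Let $\vartheta_1,\dots,\vartheta_k$ be distinct in $\T$. Put $(y_1,\dots,y_{2k})=(u,v)$ and $r_i^\pm(y)=A^\pm(y,\vartheta_i)\prod_{l\ne i}S(y-\vartheta_l)$. Then
\begin{equation}\label{eq:Rdet}
\mathcal R(u,v;\vartheta)=\pm\frac{\det\big[\,r_i^+(y_j)\ \big|\ r_i^-(y_j)\,\big]_{j\le2k,\ i\le k}}{(2\pi i)^k\,\Delta(\vartheta)^2\,\prod_{i,j=1}^kS(u_i-v_j)},
\end{equation}
with a sign that depends only on $k$.
\end{lemma}

\begin{proof}
Let $\zeta_i^\pm=\vartheta_i\pm i\delta$ with $\delta\downarrow0$. If $\theta_j$ is the eigenangle closest to $\vartheta_i$, then $|S(\theta_l-\theta_j)|\le C|S(\theta_l-\zeta_i^+)|$ for all $l$. Hence, for fixed $n$ and $\vartheta$, the function $\Delta(\theta)^2/\prod_i|P(\zeta_i^+)|^2$ is bounded by a constant times $\sum\prod_i|S(\theta_{j_i}-\zeta_i^+)|^{-2}$, where the sum runs over distinct $j_1,\dots,j_k$. The kernel $(\delta/\pi)|S(t+i\delta)|^{-2}$ is an approximate identity on $\T$. So in the limit one eigenangle is placed at each $\vartheta_i$, and dominated convergence yields
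\[
\lim_{\delta\downarrow0}\Big(\frac\delta\pi\Big)^k\,\E_U\frac{\prod_{j}P(y_j)}{\prod_iP(\zeta_i^+)P(\zeta_i^-)}
=\frac{\mathcal R(u,v;\vartheta)\,\prod_{j,i}S(y_j-\vartheta_i)}{\Delta(u)\,\Delta(v)\,\Delta(\vartheta)^2}.
\]
Insert this into \eqref{eq:Giambelli} with $d=2k$ and $\zeta=(\zeta^+,\zeta^-)$. By Cauchy's formula, the determinant on the left of \eqref{eq:Giambelli} is $\pm\Delta(y)\Delta(\zeta)/\prod_{j,l}S(y_j-\zeta_l)$. Here $\Delta(\zeta)\sim\pm(2i\delta)^k\Delta(\vartheta)^4$ and $\Delta(y)=\pm\Delta(u)\Delta(v)\prod_{i,j}S(u_i-v_j)$. Multiplying the $j$-th row on the right by $\prod_iS(y_j-\vartheta_i)$ gives \eqref{eq:Rdet}.
\end{proof}

\begin{lemma}[Asymptotics of the Ratios]\label{lem:asymp}
Assume \eqref{eq:regular} and fix $0<\varepsilon<1/2$. For large $n$ and real $\vartheta$ with $|\vartheta-y_*|\le n^{-1/2+\varepsilon}$, the following holds.
\begin{enumerate}[(a)]
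\item If $|\im y|\le1/n$, then $|A^\pm(y,\vartheta)|\le n^Ce^{nV(\re y)-nV(\vartheta)}$.
\item On the complex disc $|y-y_*|\le2n^{-1/2+\varepsilon}$,
\[
e^{ng_\pm(\vartheta)}A^\pm(y,\vartheta)=e^{ng_\pm(y)}\big(1+\mathsf e_1(y)\big)+e^{ng_\mp(y)}\,\mathsf e_2(y),
\]
where $\mathsf e_1,\mathsf e_2$ are holomorphic and $O(n^{-1/2+\varepsilon})$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $A^+$. We extend $f$, $F$ and $\Phi_y$ to the lower half-plane by reflection.

(a) Put $y_0=\re y$. In \eqref{eq:double}, take $\alpha=\re\omega(y_0)$, and move the $\zeta'$-contour to the curve $\zeta'=\omega(t+i/n)$, $t\in\R$. No pole is crossed, since by \eqref{eq:bounds} the set $\overline\Omega$ stays at distance $cn^{-1/2}$ from the zeros of $P_0$.

On the vertical line, $\partial_\beta\re\Phi_{y_0}(\alpha+i\beta)=-\im F(\alpha+i\beta)/s$. By Section~\ref{sub:domain}, the even function $\beta\mapsto\re\Phi_{y_0}(\alpha+i\beta)$ increases on $[0,\im\omega(y_0)]$ and decreases afterwards, eventually at a quadratic rate. Hence
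\begin{equation}\label{eq:vertical}
\re\Phi_{y_0}(\alpha+i\beta)\le V(y_0)-c\,(|\beta|-C)_+^2 .
\end{equation}
On the curve,
\[
\partial_t\re\Phi_\vartheta(\omega(t+i/n))=\frac1s\Big((t-\vartheta)\re\omega'-\frac1n\im\omega'\Big).
\]
Since $\re\omega'\ge\frac12$, $\im\omega$ is bounded on this curve and $\omega$ is Lipschitz near $y_*$, we get
\begin{equation}\label{eq:curve}
\re\Phi_\vartheta(\omega(t+i/n))\ge V(\vartheta)+\frac{(t-\vartheta)^2}{4s}-\frac Cn .
\end{equation}
Cauchy's estimate for the bounded function $\omega(y)-y$ gives $|\omega'(t+i/n)|\le Cn$.

By \eqref{eq:bounds}, moving $\zeta'\in\overline\Omega$ by $O(1/n)$ changes $|P_0(\zeta')|$ by a bounded factor. The maximum principle in $\zeta'$, applied on discs of radius of order $1/n$ near the removable singularities, therefore yields
\[
|\Xi(y',\zeta')|\le Cn\,e^{C|\im y'|}\,\frac{\max_\pm|P_0(y'\pm ih/2)|}{|P_0(\zeta')|}.
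\]
The points $y'\pm ih/2$ lie on the same vertical line as $y'$. Replacing $y'$ by $y'\pm ih/2$ and $y$ by $y_0$ in the Gaussian factor costs at most $e^{C(1+|\im y'|)}$. Now \eqref{eq:vertical} and \eqref{eq:curve} give (a).

(b) Use the same contours with $\alpha=\re\omega_*$, where $\omega_*=\omega(y_*)$. Split the $y'$-integral at the real axis. Both parts are entire in $y$. Since $\re F'\ge c$ near $\omega_*$, the maxima on the vertical line at $\omega_*$ and $\bar\omega_*$ are uniformly non-degenerate. By the monotonicity above and by \eqref{eq:curve}, the region where $y'$ is not in a small fixed neighbourhood of $\omega_*$ or $\bar\omega_*$, or $\zeta'$ is not in such a neighbourhood of $\omega_*$, contributes $O(e^{-cn})$. This is negligible, because $n(g_\pm(y)-g_\pm(y_*))$ and $n(g_+(\vartheta)-g_+(y_*))$ are $o(n)$, and $|e^{ng_+(y_*)}|=|e^{ng_-(y_*)}|$.

Inside these neighbourhoods, $f$ is holomorphic with uniformly bounded derivatives. Taylor expansion in \eqref{eq:Xi} gives
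\[
\Xi(y',\zeta')=e^{n(f(y')-f(\zeta'))}\Big(\frac{S(F(y')-F(\zeta'))}{S(y'-\zeta')}+O(1/n)\Big).
\]
The bracket is holomorphic, and the error bound extends across $y'=\zeta'$ by the maximum principle. The phases $\Phi_y(y')$ and $-\Phi_\vartheta(\zeta')$ have non-degenerate saddle points at $y'=\omega(y)$, at $y'=\overline{\omega(\bar y)}$ and at $\zeta'=\omega(\vartheta)$, and our contours pass near them in descent directions. By the saddle point method, the upper part equals
\[
e^{n(g_+(y)-g_+(\vartheta))}\Big(\frac{S(y-\vartheta)\sqrt{\omega'(y)\,\omega'(\vartheta)}}{S(\omega(y)-\omega(\vartheta))}+O(1/n)\Big).
\]
Here the bracket is $1+O(|y-\vartheta|+1/n)$. The lower part is given by the same expression with $g_-(y)$ and $\overline{\omega(\bar y)}$ in place of $g_+(y)$ and $\omega(y)$. Its denominator is bounded away from zero by \eqref{eq:regular}, so its bracket is $O(|y-\vartheta|+1/n)$. This proves (b).
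\end{proof}

\section{Proof of Universality}\label{sec:proof}

We now prove Theorem~\ref{thm:univ}. Fix $k$. Let $V_0,V_1,V_2$ be the values of $V,V',V''$ at $y_*$, and let $m_0,m_1$ be those of $m,m'$. Put $\theta_*=T(y_*)$ and $\kappa=\eta_*/2b$. Then
\[
\theta_*=y_*-2bV_1,\qquad 0\le\kappa\le m_0,\qquad \tau=1-2bV_2,\qquad \chi=1-2b(V_2-im_1).
\]
Passing to a subsequence, we may assume that $V_2$ and $m_1$ converge. In limiting expressions, the same letters denote the limits. Let $\Lambda=\lim\sqrt n\,(m_0-\kappa)$, which is $\infty$ in the bulk case and $0$ in the edge case.

\subsection{A Positive Representation}
In \eqref{eq:density}, integrate out $\eta_{k+1},\dots,\eta_n$ by means of \eqref{eq:Bargmann}, and use \eqref{eq:eigen} to move the heat operators to the first $k$ variables. We find that the $k$-point correlation measure of the $w_j$ is
\begin{equation}\label{eq:corr}
N_\sigma(\eta)\,d\eta\int_{x\in\T^{n-k}}|\Psi(\theta+i\eta,x)|^2\,M(d\theta,dx),\qquad \theta,\eta\in\R^k .
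\end{equation}
Here $M$ is $n!/(n-k)!$ times the convolution of $G$ with $N_\sigma$ in its last $n-k$ variables, and
\[
\Psi(w,x)=\int_{\R^k}\Delta(u,x)\,N_{2\sigma}(u-w)\,du .
\]
The measure $M$ is positive. Convolving it with $N_\sigma$ in the first $k$ variables gives $\frac{n!}{(n-k)!}\,p$. So if we regard $w\in\C^k$ as a parameter \emph{independent of $\theta$}, then \eqref{eq:R} gives
\begin{multline}\label{eq:smoothed}
\int N_\sigma(\vartheta-\theta)\,|\Psi(w,x)|^2\,M(d\theta,dx)\\
=\iint\mathcal R(u,v;\vartheta)\,N_{2\sigma}(u-w)\,N_{2\sigma}(v-\bar w)\,du\,dv .
\end{multline}

We introduce local variables, componentwise, by
\[
\theta=\theta_*+\frac{\hat\theta}{\sqrt n},\qquad \eta=\eta_*+\frac{\hat\eta}{\sqrt n},\qquad w=\theta_*+i\eta_*+\frac{\hat w}{\sqrt n},\qquad y=y_*+\frac{\hat y}{\sqrt n},
\]
where $y$ stands for any of $u,v,\vartheta$. Define
\begin{align*}
\hat\Psi(\hat w,x)&=\Psi(w,x)\prod_{j=1}^k\exp\big(-nV_0+nb(V_1-i\kappa)^2-\sqrt n\,(V_1-i\kappa)\hat w_j\big),\\
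\hat M(d\hat\theta,dx)&=M(d\theta,dx)\prod_{j=1}^k\exp\big(2nV_0-2nbV_1^2+2\sqrt n\,V_1\hat\theta_j\big),\\
\nu_n(d\hat\theta;\hat w)&=\int_x|\hat\Psi(\hat w,x)|^2\,\hat M(d\hat\theta,dx),\\
\hat{\mathcal R}&=n^{-k/2}\,\mathcal R(u,v;\vartheta)\prod_{j=1}^k\exp\big(\sqrt n\,V_1(2\hat\vartheta_j-\hat u_j-\hat v_j)\big).
\end{align*}
Expanding the squares in the Gaussian factors shows that the correlation measure \eqref{eq:corr} equals
\begin{equation}\label{eq:corrhat}
N_b(\hat\eta)\,d\hat\eta\;\nu_n(d\hat\theta;\hat\theta+i\hat\eta),
\end{equation}
and that \eqref{eq:smoothed} becomes
\begin{multline}\label{eq:smoothedhat}
\int N_b(\hat\vartheta-\hat\theta)\,\nu_n(d\hat\theta;\hat w)\\
=\iint\hat{\mathcal R}\;e^{i\sqrt n\,\kappa\sum_j(\hat u_j-\hat v_j)}\,N_{2b}(\hat u-\hat w)\,N_{2b}(\hat v-\overline{\hat w})\,d\hat u\,d\hat v .
\end{multline}

\subsection{The Limit after Smoothing}
For $\lambda\in\R$ and $\hat w,\hat w'\in\C$, let
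\begin{align}
\psi_\lambda(\hat w)&=\int_\R e^{i\lambda t+(V_2-im_1)t^2/2}N_{2b}(t-\hat w)\,dt
=\frac1{\sqrt\chi}\exp\Big(\frac{(\hat w+2ib\lambda)^2}{4b\chi}-\frac{\hat w^2}{4b}\Big),\label{eq:psi}\\
L(\hat w,\hat w')&=\frac1{2\pi}\int_{-\Lambda}^\infty\psi_\lambda(\hat w)\,\overline{\psi_\lambda(\hat w')}\,d\lambda .\notag
\end{align}
The integrals converge because $\re\chi=\tau>0$.

\begin{proposition}\label{prop:smoothed}
Let $\hat\vartheta\in\R^k$ have distinct entries. Then, locally uniformly in $\hat w\in\C^k$,
\[
\int N_b(\hat\vartheta-\hat\theta)\,\nu_n(d\hat\theta;\hat w)\ \longrightarrow\ e^{-V_2|\hat\vartheta|^2}\det[L(\hat w_i,\hat w_j)]_{i,j=1}^k .
\]
\end{proposition}

\begin{proof}
Since $\mathcal R$ is a trigonometric polynomial in $u$ and $v$, we may shift the contours in \eqref{eq:smoothedhat} to $\im\hat u_j=n^{-1/2}$ and $\im\hat v_j=-n^{-1/2}$. There $|S(u_i-v_j)|\ge c/n$, and the factors $e^{\pm i\sqrt n\kappa\hat y}$ and $e^{\pm i\sqrt nm_0\hat y}$ are bounded. As before, $y=(u,v)$. Fix a small $\varepsilon>0$, depending on $k$.

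\emph{The tails.} By Lemmas~\ref{lem:R} and~\ref{lem:asymp}(a), the integrand is bounded by $n^C\prod_{j\le2k}\exp(q(\re\hat y_j)+C|\hat y_j|)$, where
\begin{align*}
q(t)&=nV\big(y_*+t/\sqrt n\big)-nV_0-\sqrt n\,V_1t-\frac{t^2}{4b}\\
&=-\frac n{2b}\int_{y_*}^{y_*+t/\sqrt n}\big(T(y)-T(y_*)\big)\,dy .
\end{align*}
Recall that $T$ is non-decreasing, that $T'\ge c$ near $y_*$, and that $T(y)-y$ is bounded. Hence $q(t)\le-ct^2$ for all real $t$. So the region where some $|\hat y_j|>n^\varepsilon$ is negligible.

\emph{The central region.} Put
\[
e_\pm(t)=\exp\big(\mp i\sqrt n\,m_0t+(V_2\mp im_1)t^2/2\big),\qquad \ell_i(t)=\prod_{l\ne i}(t-\hat\vartheta_l),
\]
and $\ell=(\ell_1,\dots,\ell_k)$. In the determinant in \eqref{eq:Rdet}, multiply the column of $r_i^\pm$ by $n^{(k-1)/2}e^{ng_\pm(\vartheta_i)}$. By Lemma~\ref{lem:asymp}(b) and a Taylor expansion of $g_\pm$, the $j$-th row becomes
\[
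e^{\sqrt nV_1\hat y_j}\sum_\pm e^{ng_\pm(y_*)}\,e_\pm(\hat y_j)\,\mathbf r_\pm(\hat y_j).
\]
Here the row vectors $\mathbf r_\pm(t)$ are holomorphic for $|t|\le2n^\varepsilon$, and they differ from $(\ell(t),0)$ and $(0,\ell(t))$, respectively, by $O(n^{-1/2+C\varepsilon})$.

Expand the determinant by multilinearity into a sum over the sets $J\subset\{1,\dots,2k\}$ of rows in which the sign $+$ is chosen. Let $\Delta_0$ denote the ordinary Vandermonde determinant. The determinant formed by the $\mathbf r_+(\hat y_j)$, $j\in J$, and the $\mathbf r_-(\hat y_j)$, $j\notin J$, is antisymmetric in each of the two groups of variables. It is therefore divisible by $\Delta_0(\hat y_J)\Delta_0(\hat y_{J^c})$. Without the error terms, the quotient is $\pm\Delta_0(\hat\vartheta)^2$ if $|J|=k$, and zero otherwise. The error terms change the quotient by $O(n^{-1/2+C\varepsilon})$. To see this, apply the maximum principle on a polydisc whose radii lie in $[n^\varepsilon,2n^\varepsilon]$ and differ pairwise by at least $1$. Collecting all factors in \eqref{eq:Rdet}, we arrive at
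\begin{multline}\label{eq:expansion}
\hat{\mathcal R}=\pm\frac{e^{-V_2|\hat\vartheta|^2}}{(2\pi i)^k}\sum_J\prod_{j\in J}e_+(\hat y_j)\prod_{j\notin J}e_-(\hat y_j)\\
\times\frac{\Delta_0(\hat y_J)\,\Delta_0(\hat y_{J^c})}{\prod_{i,j}(\hat u_i-\hat v_j)}\Big(\epsilon_J+O(n^{-1/2+C\varepsilon})\Big).
\end{multline}
Here $\epsilon_J=0$ unless $|J|=k$, in which case $\epsilon_J$ is the sign in the Laplace expansion along the first $k$ columns.

The fraction in \eqref{eq:expansion} is, up to sign, a product of two expressions of the form $\Delta_0(\hat u_I)\Delta_0(\hat v_{I'})/\prod_{i\in I,j\in I'}(\hat u_i-\hat v_j)$ in disjoint sets of variables. Each of them is a Cauchy--Vandermonde determinant. So the fraction is bounded by a polynomial times a sum of products of factors $|\hat u_i-\hat v_j|^{-1}$ in which every variable occurs at most once. Moreover, $|e_\pm(t)N_{2b}(t-\hat w_j)|\le Ce^{-c|t|^2}$ on our contours. As $|\im(\hat u_i-\hat v_j)|=2n^{-1/2}$, the error terms contribute $O(n^{-1/2+C\varepsilon}\log^kn)=o(1)$ to \eqref{eq:smoothedhat}.

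The main terms are summed by the identity \cite{Ok}
\[
\frac{\det\big[e_+(\hat y_j)\hat y_j^{\,l-1}\,\big|\,e_-(\hat y_j)\hat y_j^{\,l-1}\big]_{j\le2k,\,l\le k}}{\prod_{i,j}(\hat u_i-\hat v_j)}
=\pm\det\Big[\frac{e_-(\hat u_i)e_+(\hat v_j)-e_+(\hat u_i)e_-(\hat v_j)}{\hat u_i-\hat v_j}\Big],
\]
which follows by expanding both sides over $J$ and using Cauchy's formula. In the main terms the integrals may be extended back to the full lines. Each variable then occurs in a single row or a single column of the last determinant. Thus \eqref{eq:smoothedhat} equals $\pm e^{-V_2|\hat\vartheta|^2}\det[L_n(\hat w_i,\hat w_j)]+o(1)$, where
\[
L_n(\hat w,\hat w')=\iint\frac{e_-(t)e_+(t')-e_+(t)e_-(t')}{2\pi i\,(t-t')}\,e^{i\sqrt n\kappa(t-t')}N_{2b}(t-\hat w)N_{2b}(t'-\overline{\hat w'})\,dt\,dt'
\]
with $\im(t-t')>0$. For such $t,t'$ and any real $\lambda_0$,
\[
-\frac{e^{i\lambda_0(t-t')}}{2\pi i\,(t-t')}=\frac1{2\pi}\int_{\lambda_0}^\infty e^{i\lambda(t-t')}\,d\lambda .
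\]
Therefore
\[
L_n(\hat w,\hat w')=\frac1{2\pi}\int_{-\sqrt n(m_0-\kappa)}^\infty\psi_\lambda(\hat w)\overline{\psi_\lambda(\hat w')}\,d\lambda-\frac1{2\pi}\int_{\sqrt n(m_0+\kappa)}^\infty\tilde\psi_\lambda(\hat w)\overline{\tilde\psi_\lambda(\hat w')}\,d\lambda,
\]
where $\tilde\psi_\lambda$ is $\psi_\lambda$ with $m_1$ replaced by $-m_1$. By \eqref{eq:psi}, both integrands have Gaussian decay in $\lambda$. Since $m_0+\kappa\ge c_0$, we conclude that $L_n\to L$ locally uniformly.

The overall sign depends only on $k$. It is $+$, because the left-hand side of \eqref{eq:smoothedhat} is non-negative and $\det[L(\hat w_i,\hat w_j)]$ is a Gram determinant which does not vanish identically.
\end{proof}

\subsection{Removing the Smoothing}
Let $\gamma(t)=\tau^{-1/2}e^{-V_2t^2/\tau}$, so that $(N_b*\gamma)(t)=e^{-V_2t^2}$. Fix $\hat w\in\C^k$ and a vector $\hat\vartheta^0$ with distinct entries. Proposition~\ref{prop:smoothed}, applied to all $\hat\vartheta$ near $\hat\vartheta^0$, says that the moment generating functions of the finite \emph{positive} measures $N_b(\hat\vartheta^0-\hat\theta)\,\nu_n(d\hat\theta;\hat w)$ converge in a neighbourhood of the origin. By the continuity theorem for moment generating functions,
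\begin{equation}\label{eq:vague}
\nu_n(d\hat\theta;\hat w)\ \longrightarrow\ \det[L(\hat w_i,\hat w_j)]\prod_j\gamma(\hat\theta_j)\,d\hat\theta\qquad\text{vaguely}.
\end{equation}
The proposition also shows that $\nu_n(\mathcal K;\hat w)$ is bounded for each compact $\mathcal K$, locally uniformly in $\hat w$.

In \eqref{eq:corrhat} we need $\hat w=\hat\theta+i\hat\eta$ rather than a fixed $\hat w$. Since $\hat\Psi$ is holomorphic in $\hat w$, Cauchy's estimate gives, for $|\hat w'-\hat w|\le\delta\le\frac14$,
\[
\big||\hat\Psi(\hat w',x)|^2-|\hat\Psi(\hat w,x)|^2\big|\le C\delta\int_{|\hat w''-\hat w|\le1}|\hat\Psi(\hat w'',x)|^2\,d\hat w'' .
\]
Take a continuous test function with compact support. Cut the range of $\hat\theta$ into cubes of diameter $\delta$, and on each cube replace $\re\hat w$ by the centre of the cube. By the last two bounds, the total error is $O(\delta)$, uniformly in $n$ and locally uniformly in $\hat\eta$. Now apply \eqref{eq:vague} on each cube, use dominated convergence in $\hat\eta$, and let $\delta\to0$. We find that the correlation measure \eqref{eq:corrhat} converges vaguely to the measure with density
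\begin{equation}\label{eq:limit}
\det[L(\hat w_i,\hat w_j)]\prod_{j=1}^k\gamma(\re\hat w_j)\,N_b(\im\hat w_j).
\end{equation}

\subsection{Identification of the Kernel}
For $\Lambda=\infty$, Plancherel's theorem gives
\begin{align*}
L(\hat w,\hat w')&=\int_\R e^{V_2t^2}N_{2b}(t-\hat w)N_{2b}(t-\overline{\hat w'})\,dt\\
&=\frac{1}{\sqrt{8\pi b\tau}}\;e^{\hat w\overline{\hat w'}/4b\tau}\,\mathsf h(\hat w)\,\overline{\mathsf h(\hat w')},
\end{align*}
where $\mathsf h(\hat w)=\exp((1-2\tau)\hat w^2/8b\tau)$. Using $V_2=(1-\tau)/2b$, we have
\[
|\mathsf h(\hat w)|^2\,\gamma(\re\hat w)\,N_b(\im\hat w)=\frac{e^{-|\hat w|^2/4b\tau}}{\sqrt{2\pi b\tau}} .
\]
Substitute $\hat w=(i\chi/|\chi|)\sqrt{4b\tau}\,\hat z$, which has the Jacobian $4b\tau$. Then \eqref{eq:limit} becomes the determinant in Theorem~\ref{thm:univ}(a).

For $\Lambda=0$, put $\lambda'=\lambda\sqrt{2b\tau}/|\chi|$. By \eqref{eq:psi}, the product $\psi_\lambda(\hat w)\overline{\psi_\lambda(\hat w')}$ depends on $\lambda$ only through the factor
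\[
\exp\Big(-\Big(\lambda'+\frac{\hat z+\overline{\hat z'}}{\sqrt2}\Big)^2\Big).
\]
Restricting the integral from $\R$ to $[0,\infty)$ thus multiplies the kernel by $\frac12\erfc((\hat z+\overline{\hat z'})/\sqrt2)$. This gives Theorem~\ref{thm:univ}(b). The limits do not depend on the subsequence, and the proof is complete.\qed

\section{Conclusion}\label{sec:concl}

We have extended the exact description of the eigenvalues of matrix products from bi-unitarily invariant factors to Brownian motion on $\GL(n,\C)$ with an arbitrary unitary initial condition. The one-body weight in \eqref{eq:KK} is replaced by a Gaussian in the logarithmic radii times a many-body weight in the angles, whose Gaussian smoothing is the unitary heat kernel. This relation and the positivity of the weight are enough to prove Ginibre universality in the bulk and at the edge.

Our analysis does not cover the boundary points on the unit circle, where $m$ vanishes. These include the critical point at which the domain closes up to an annulus ($s=4$ for $U_0=1$), where different local statistics should appear. The formulas \eqref{eq:double}, \eqref{eq:Rdet} and \eqref{eq:smoothed} are exact and remain valid there. We have also not treated non-unitary initial conditions, for which the independence in Step 1 of the proof of Theorem~\ref{thm:density} fails, or Brownian motion on $\GL(n,\R)$.

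\begin{thebibliography}{99}
\bibitem{AB} G. Akemann and Z. Burda, Universal microscopic correlation functions for products of independent Ginibre matrices, \emph{J. Phys. A} 45 (2012), 465201.
\bibitem{ASW} G. Akemann, E. Strahov and T. R. W\"urfel, Averages of products and ratios of characteristic polynomials in polynomial ensembles, \emph{Ann. Henri Poincar\'e} 21 (2020).
\bibitem{Bi1} P. Biane, Free Brownian motion, free stochastic calculus and random matrices, in \emph{Free Probability Theory}, Fields Inst. Commun. 12, AMS, 1997.
\bibitem{Bi2} P. Biane, Segal--Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems, \emph{J. Funct. Anal.} 144 (1997), 232--286.
\bibitem{Bis} J.-M. Bismut, \emph{Hypoelliptic Laplacian and Orbital Integrals}, Princeton Univ. Press, 2011.
\bibitem{BOS} A. Borodin, G. Olshanski and E. Strahov, Giambelli compatible point processes, \emph{Adv. Appl. Math.} 37 (2006), 209--248.
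\bibitem{BCKP} T. Brailovskaya, N. A. Cook, T. Kemp and F. Parraud, Eigenvalues of Brownian motions on $\GL(N,\C)$, preprint (2025).
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, Edge universality for non-Hermitian random matrices, \emph{Probab. Theory Related Fields} 179 (2021), 1--28.
\bibitem{DHK} B. K. Driver, B. C. Hall and T. Kemp, The Brown measure of the free multiplicative Brownian motion, \emph{Probab. Theory Related Fields} 184 (2022), 209--273.
\bibitem{For} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton Univ. Press, 2010.
\bibitem{FKS} Y. V. Fyodorov, B. A. Khoruzhenko and H.-J. Sommers, Almost Hermitian random matrices: crossover from Wigner--Dyson to Ginibre eigenvalue statistics, \emph{Phys. Rev. Lett.} 79 (1997), 557--560.
\bibitem{GJJN} E. Gudowska-Nowak, R. A. Janik, J. Jurkiewicz and M. A. Nowak, Infinite products of large random matrices and matrix-valued diffusion, \emph{Nuclear Phys. B} 670 (2003), 479--507.
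\bibitem{Hall} B. C. Hall, The Segal--Bargmann ``coherent state'' transform for compact Lie groups, \emph{J. Funct. Anal.} 122 (1994), 103--151.
\bibitem{HH1} B. C. Hall and C.-W. Ho, The Brown measure of a family of free multiplicative Brownian motions, \emph{Probab. Theory Related Fields} 186 (2023).
\bibitem{HH2} B. C. Hall and C.-W. Ho, The heat flow conjecture for polynomials and random matrices, \emph{Lett. Math. Phys.} 115 (2025).
\bibitem{HZ} C.-W. Ho and P. Zhong, Brown measures of free circular and multiplicative Brownian motions with self-adjoint and unitary initial conditions, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{Joh} K. Johansson, Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices, \emph{Comm. Math. Phys.} 215 (2001), 683--705.
\bibitem{Kemp} T. Kemp, The large-$N$ limits of Brownian motions on $\mathbb{GL}_N$, \emph{Int. Math. Res. Not.} (2016).
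\bibitem{KKa} M. Kieburg and H. K\"osters, Exact relation between singular value and eigenvalue statistics, \emph{Random Matrices Theory Appl.} 5 (2016), 1650015.
\bibitem{KK} M. Kieburg and H. K\"osters, Products of random matrices from polynomial ensembles, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019), 98--126; arXiv:1601.03724.
\bibitem{LW} D.-Z. Liu and Y. Wang, Universality for products of random matrices I: Ginibre and truncated unitary cases, \emph{Int. Math. Res. Not.} (2016).
\bibitem{LNW} R. Lohmayer, H. Neuberger and T. Wettig, Possible large-$N$ transitions for complex Wilson loop matrices, \emph{J. High Energy Phys.} 11 (2008), 053.
\bibitem{MO} A. Maltsev and M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, preprint (2023).
\bibitem{NRW} J. R. Norris, L. C. G. Rogers and D. Williams, Brownian motions of ellipsoids, \emph{Trans. Amer. Math. Soc.} 294 (1986), 757--765.
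\bibitem{Ok} S. Okada, Applications of minor summation formulas to rectangular-shaped representations of classical groups, \emph{J. Algebra} 205 (1998), 337--367.
\bibitem{Shch} T. Shcherbina, On universality of bulk local regime of the deformed Gaussian unitary ensemble, \emph{J. Math. Phys. Anal. Geom.} 5 (2009).
\bibitem{Zh} P. Zhong, On the free convolution with a free multiplicative analogue of the normal distribution, \emph{J. Theoret. Probab.} 28 (2015), 1354--1379.
\end{thebibliography}

\end{document}
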